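\documentclass[oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\Hyp}{\mathbb H^2}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Wc}{\mathcal W}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title{Resonances near $\delta/2$ for generic Schottky surfaces}
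\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jakobson and Naud conjectured that a Schottky surface has infinitely many resonances with $\re s>\delta/2-\eps$, for every $\eps>0$. We prove this for $\eps=3\delta/|\chi|$ and a generic surface in any Teichm\"uller space. For generic Schottky groups of infinite rank we prove it for every $\eps>0$, with zeros of the Selberg zeta function in place of resonances.
\end{abstract}

\maketitle

\section{Introduction}

How large can the spectral gap of a typical Schottky surface be? Here a \emph{Schottky surface} is an infinite area quotient $X=\Gamma\backslash\Hyp$ by a non-elementary, torsion-free, convex cocompact Fuchsian group. We write $\chi$ for its Euler characteristic and $\delta\in(0,1)$ for the critical exponent of $\Gamma$, which is also the dimension of the limit set.

We first recall the spectral background, for which we refer to \cite{Bor}. The resolvent $(\Delta_X-s(1-s))^{-1}$ continues meromorphically to $\CC$, and its poles are the \emph{resonances} of $X$. The rightmost one is $s=\delta$. The high frequency resonances are located by the number
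\[
G(X)=\inf\{\sigma\in\RR\mid X\text{ has finitely many resonances with }\re s>\sigma\}.
\]
Jakobson and Naud \cite{JN} conjectured that $G(X)=\delta/2$. Calder\'on, Magee and Naud \cite{CMN} proved that a random cover of large degree has, with high probability, no new resonances in any fixed compact subset of $\{\re s>\delta/2\}$. The reason to regard $\delta/2$ as the best possible gap is the inequality $G(X)\ge\delta/2$, which is open. The best lower bounds we know of are those of \cite{JN}:
\begin{equation}\label{eq:JN}
G(X)\ge\frac\delta2-\delta^2\quad\text{if }\delta\le\frac12,
\end{equation}
and $G(X)\ge\delta/2-1/4$ if $\delta>1/2$ and $\Gamma$ lies in an arithmetic group.

We say that a property is \emph{generic} if it holds outside a countable union of nowhere dense sets. The Teichm\"uller space of a Schottky surface, with free boundary lengths, has dimension $3|\chi|$. Our main result is the following.

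\begin{thm}\label{thm:main}
Let $\Tc$ be a smooth submanifold of dimension $d\ge1$ of the Teichm\"uller space of a Schottky surface. For generic $X\in\Tc$,
\[
G(X)\ge\frac\delta2-\frac{4\delta(1+\delta)}{d+4},\qquad\delta=\delta(X).
\]
In particular, a generic Schottky surface of Euler characteristic $\chi$ satisfies
\[
G(X)>\frac\delta2-\frac{3\delta}{|\chi|}.
\]
\end{thm}

There is no assumption on the geometry of $X$, and the error depends only on $\delta$ and the number of parameters. On the whole Teichm\"uller space the first bound exceeds $\delta/2-\delta^2$ whenever $\delta>4/(3|\chi|)$, and it is positive for every $\delta$ once $|\chi|\ge4$. Resonances persist in finite covers, so no finite cover of a generic $X$ has a spectral gap larger than $\delta/2+3\delta/|\chi|$.

The error disappears when there are infinitely many parameters. In Section \ref{sub:groups} we define spaces $\Sc$ of Schottky groups of infinite rank. Their quotients are complete surfaces of curvature $-1$, obtained by attaching a sequence of thinner and thinner handles to any given Schottky surface.

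\begin{thm}\label{thm:infinite}
The Selberg zeta function of every $\Gamma\in\Sc$ extends holomorphically to $\{\re s>0\}$. For generic $\Gamma\in\Sc$ it has infinitely many zeros with $\re s>\delta/2-\eps$, for every $\eps>0$.
\end{thm}

Theorem \ref{thm:main} also shows that a bounded number of small twists suffices to put infinitely many resonances near or beyond $\re s=\delta/2$. This applies, for example, to the covers of \cite{CMN}.

\begin{cor}\label{cor:twist}
Let $\eps>0$. Take $d\ge8/\eps$ disjoint simple closed geodesics in the interior of the convex core of a Schottky surface. The surface $X'$ obtained by a generic twist along them satisfies $G(X')>\delta(X')/2-\eps$.
\end{cor}

Both theorems rest on a statement about length functions which holds at \emph{every} point of $\Tc$ and may have other uses. Throughout the paper we put
\begin{equation}\label{eq:nu}
k=\left\lfloor\frac{d+1}2\right\rfloor,\qquad\nu=\frac1{k+2}\le\frac2{d+4}.
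\end{equation}
A \emph{$\rho$-cube} is a half-open cell of the grid $\rho\ZZ^d$.

\begin{thm}\label{thm:sep}
Let $\Tc$ be as above, let $X\in\Tc$, and fix local coordinates on $\Tc$ at $X$. For each $\eps>0$ there are arbitrarily large $L$ such that the gradients at $X$ of the lengths of the closed geodesics with length in $[L,L+1]$ meet at least $e^{(\delta-2\nu\delta-\eps)L}$ distinct $e^{-(\nu+\eps)L}$-cubes.
\end{thm}

There are about $e^{\delta L}$ such geodesics. So, for large $d$, the gradient nearly determines the geodesic, even when it is known only to precision $e^{-(\nu+\eps)L}$.

\begin{rem}
These results fall short of the conjecture. In finite rank we do not reach $\delta/2$ exactly. Our statements are generic in the sense of Baire, and we do not prove them for every or almost every surface. In infinite rank we study the zeta function only, not the resolvent. We say nothing about the opposite inequality $G(X)\le\delta/2$.
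\end{rem}

\subsection{The Alon--Boppana bound}

The second eigenvalue of a $p$-regular graph on $n$ vertices is at least $2\sqrt{p-1}-o(1)$ as $n\to\infty$ \cite{Nil}. By Friedman's theorem \cite{Fri}, random regular graphs attain this bound asymptotically. The theorem of \cite{CMN} is an analog of Friedman's, and its authors single out the analog of the Alon--Boppana bound as a much harder problem. Theorem \ref{thm:main} is such a bound, with $|\chi|$ measuring the size of the surface.

The proof for graphs uses that the adjacency operator is self-adjoint. Resonances are not governed by a self-adjoint operator, and at high frequency the closed geodesics contribute oscillating terms. Our task is to show that these terms do not cancel more than random ones would.

\subsection{Earlier work}

Guillarmou and Naud \cite{GN} proved that $G(X)\ge-\delta^2$. Their argument, the proof of \eqref{eq:JN} and ours all use the bound of Guillop\'e, Lin and Zworski \cite{GLZ} on the Selberg zeta function. Upper bounds for $G(X)$ were obtained by Naud \cite{Nau05} and by Bourgain and Dyatlov \cite{BD17,BD18}, and recently by Cohen and Dyatlov \cite{CD} and by Soares \cite{Soa}.

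The study of resonances of random covers began in \cite{MN}. Moy \cite{Moy} treats Pollicott--Ruelle resonances of random covers of Anosov surfaces. He shows that his threshold cannot be improved if one also requires uniform polynomial resolvent bounds. No resolvent bound is assumed here.

Parameters have been used before to produce resonances, for instance by Christiansen \cite{Chr} for potentials and by Naud \cite{Nau19} for circle extensions of Anosov maps. Our mean square estimate is a one-sided form of Berry's diagonal approximation \cite{Ber}. Rudnick \cite{Rud} justifies that approximation for closed surfaces by averaging over moduli space, letting the genus tend to infinity first. Here the topology is fixed and the frequency tends to infinity.

\subsection{Outline of the argument and plan of the paper}

Let $S_L(t)$ be a smoothed sum of $e^{-it\ell_\gamma}$ over the closed geodesics of length about $L$. If $G(X)<\sigma$, the explicit formula gives $|S_L(t)|\ll|t|^\delta e^{\sigma L}$ for large $t$. So we want to show that $|S_L(t)|$ is about $e^{\delta L/2}$ for some $t\le T$, with $\log T$ much smaller than $L$.

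Jakobson and Naud average $|S_L|^2$ against a Gaussian of width $T$. All terms are then positive, and the diagonal gives a lower bound. The frequencies near $0$, where there is no cancellation, must be removed, and this forces $T>e^{\delta L}$. That is the origin of the term $\delta^2$ in \eqref{eq:JN}.

We keep their positivity argument and also average over a tiny ball in $\Tc$. Pairs of geodesics with different length gradients then drop out by non-stationary phase. If a typical geodesic shares its gradient with few others, removing the low frequencies costs little, and we can take $\log T=O(L/d)$.

The main work is thus to separate gradients. We build many geodesics along which the gradient accumulates following a prescribed polynomial curve. Cut such a geodesic into a past and a future. Its gradient is a function of the past, plus a function of the future, plus an explicit interaction. If gradients often coincided, we could form many chains by alternately changing the past, and changing the future without changing the gradient. Along a chain the unknown functions cancel. Comparing two chains with the same ends gives a linear relation among at most $d$ chords of the curve, and these chords are linearly independent. Counting chains with given ends is a familiar device; compare \cite{KT}.

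Section \ref{sec:prelim} contains the background, and Section \ref{sec:apriori} collects estimates on lengths and their gradients. In Section \ref{sec:mean} we prove the mean square bound, assuming a robust form of Theorem \ref{thm:sep} which is established in Section \ref{sec:sep}. The main theorems are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Schottky groups of finite and infinite rank}\label{sub:groups}

The alphabet is $\{\pm1,\dots,\pm N\}$ with $N\ge2$ (finite rank) or $\ZZ\setminus\{0\}$ (infinite rank). Take open disks $D_a\subset\CC$ centered on $\RR$, with pairwise disjoint closures and bounded union. Take numbers $\theta_a=\theta_{-a}\in(0,1)$ and matrices $\gamma_a\in\SL(2,\RR)$ with $\gamma_{-a}=\gamma_a^{-1}$ and
\begin{equation}\label{eq:pingpong}
\gamma_a(\widehat\CC\setminus D_{-a})\subset\theta_aD_a .
\end{equation}
Here $\theta D$ is the disk concentric with $D$ whose radius is $\theta$ times that of $D$. The group $\Gamma$ generated by the $\gamma_a$ is free and discrete. Condition \eqref{eq:pingpong} is open in each $\gamma_a$, also among complex matrices. Every Schottky surface arises from such data with $N=1+|\chi|$: take the classical Schottky disks provided by \cite{But} and enlarge them slightly.

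In infinite rank we also require that $\theta_a\ll e^{-|a|}$ and that the disks $(1+c)D_a$ are pairwise disjoint for some $c>0$. Fix such disks and numbers. For each $j\ge1$, the matrices $\gamma_j$ satisfying \eqref{eq:pingpong} for $a=\pm j$ form a nonempty open subset of $\SL(2,\RR)$. We let $\Sc$ be the product of these sets, with the product topology. It is a Polish space, so generic subsets are dense. Any data of finite rank can be extended to a point of such a space.

In both cases $\delta\in(0,1]$ denotes the critical exponent of $\Gamma$. By a theorem of Sullivan \cite{Sul}, in infinite rank the exponents of the subgroups $\Gamma_N=\langle\gamma_1,\dots,\gamma_N\rangle$ converge to $\delta$.

A \emph{word} is a sequence $w=a_1\cdots a_m$ with $a_{i+1}\ne-a_i$. We put $|w|=m$ and $\gamma_w=\gamma_{a_1}\cdots\gamma_{a_m}$. The word is \emph{cyclic} if $m\ge1$ and $a_1\ne-a_m$. In that case $\gamma_w$ has an attracting fixed point in $D_{a_1}$ with multiplier $e^{-\ell_w}$, where $\ell_w$ is the length of the corresponding closed geodesic. By the Schwarz lemma, $\gamma_a:D_b\to D_a$ contracts the Poincar\'e metrics by a factor $\theta_a$ when $b\neq-a$. Hence
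\begin{equation}\label{eq:lower}
\ell_w\ge\sum_{i}\log(1/\theta_{a_i})\gg|w|.
\end{equation}

For a nonempty word $w$, let $c_w$ be the lower left entry of $\gamma_w$, and set
\[
w^+=\gamma_w(\infty)\in D_{a_1},\qquad w^-=\gamma_w^{-1}(\infty)\in D_{-a_m},\qquad\lambda(w)=2\log|c_w|.
\]
Then
\begin{equation}\label{eq:mobius}
\gamma_w(z)=w^+-\frac{c_w^{-2}}{z-w^-},\qquad|\tr\gamma_w|=|c_w|\,|w^+-w^-|.
\end{equation}
Taking for $z$ a point far from all the disks shows that $|c_w|\gg1$. All entries of $\gamma_w$ are therefore $O(|c_w|)$, and $\lambda(w)$ differs from the distance between $i$ and $\gamma_w(i)$ by $O(1)$. So $\delta$ is the abscissa of convergence of $\sum_we^{-s\lambda(w)}$.

\begin{lem}\label{lem:count}
If $s>\delta$, then $\sum_{w\text{ cyclic}}e^{-s\ell_w}<\infty$.
\end{lem}

\begin{proof}
Choose $N_1$ with $\sum_{|a|>N_1}\theta_a^s<1$. By \eqref{eq:lower}, the words using only letters $|a|>N_1$ contribute a finite amount. Any other cyclic word has a rotation $w$ beginning with a letter $|a|\le N_1$. For this rotation $|w^+-w^-|\gg1$, so $\ell_w\ge\lambda(w)-O(1)$ by \eqref{eq:mobius}. Each $w$ has at most $|w|\ll\ell_w$ rotations, and the claim follows.
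\end{proof}

\subsection{Families}\label{sub:families}

A \emph{$d$-dimensional family} through $\Gamma$ is a smooth map $\tau\mapsto(\gamma_a(\tau))$, defined near $0\in\RR^d$, which satisfies \eqref{eq:pingpong} and $\gamma_a(0)=\gamma_a$, and has the following two properties for some finite $N\ge2$:
\begin{enumerate}
\item only the generators with $|a|\le N$ depend on $\tau$;
\item the vectors $\nabla\ell_w$, for cyclic words $w$ in the letters $|a|\le N$, span $\RR^d$.
\end{enumerate}
We write $\Gamma'=\Gamma_N$; in finite rank we take $\Gamma'=\Gamma$. Gradients are with respect to $\tau$, and all quantities are evaluated at $\tau=0$ unless $\tau$ is displayed.

Finitely many length functions give local coordinates on Teichm\"uller space, since the Fenchel--Nielsen parameters can be recovered from them; see \cite{Bus}. Thus a chart of a $d$-dimensional submanifold $\Tc$ lifts to a $d$-dimensional family.

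\begin{lem}\label{lem:deriv}
For $\tau$ in a fixed neighborhood of $0$, every cyclic word $w$ and every multi-index $\alpha$, we have $|\partial^\alpha\ell_w(\tau)|\ll_\alpha\ell_w$. Moreover $|\nabla w^\pm|\ll1$ for all nonempty words $w$.
\end{lem}

\begin{proof}
Condition \eqref{eq:pingpong} persists when $(\gamma_1,\dots,\gamma_N)$ varies in a small complex ball. On this ball the points $w^\pm$ are holomorphic and uniformly bounded. The multiplier of a cyclic word is holomorphic, nonzero and of modulus less than one. So $\ell_w$ extends holomorphically with positive real part, and by Carath\'eodory's inequality it is bounded on a smaller ball by a constant times its value at the center. Now apply Cauchy's estimates and the chain rule.
\end{proof}

\subsection{The Selberg zeta function}

For $\re s>\delta$ the Selberg zeta function is
\begin{equation}\label{eq:zeta}
Z(s)=\prod_{\gamma}\prod_{j\ge0}\bigl(1-e^{-(s+j)\ell_\gamma}\bigr)=\exp\Bigl(-\sum_{w\text{ cyclic}}\frac1{|w|}\,\frac{e^{-s\ell_w}}{1-e^{-\ell_w}}\Bigr),
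\end{equation}
where $\gamma$ runs over the oriented primitive closed geodesics. In finite rank $Z$ is entire, and its nonreal zeros are the nonreal resonances \cite{PP}, \cite[Theorem 10.1]{Bor}. So $G(X)$ can equally be defined using zeros of $Z$.

\begin{prop}\label{prop:growth}
In finite rank, $\log|Z(s)|\le C(1+|\im s|)^\delta$ when $\re s$ stays in a compact subset of $\RR$. In infinite rank, $Z$ extends holomorphically to $\{\re s>0\}$, and $\log|Z(s)|\le C(1+|\im s|)^3$ when $\re s$ stays in a compact subset of $(0,\infty)$.
\end{prop}

\begin{proof}
The first assertion is the main theorem of \cite{GLZ}. For the second, use real affine maps to identify each $D_a$ with the unit disk $\DD$. For $b\ne-a$, the map $\gamma_a$ becomes a real M\"obius map $g_{ab}:(1+c)\DD\to\theta_a\DD$. On $\DD$ we have $|g_{ab}'|\le\theta_a/c$ and $|\arg g_{ab}'|<\pi$. On the direct sum of Hardy spaces $\bigoplus_aH^2(\DD)$ define
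\[
(\Lc_sf)_b=\sum_{a\ne-b}(\theta_b/\theta_a)^{s/2}\,(g_{ab}')^s\,f_a\circ g_{ab}.
\]
The monomials $e_{a,j}=z^j$ in the $a$-th summand form an orthonormal basis. For $s=\sigma+it$, with $\sigma$ in a compact subset of $(0,\infty)$,
\[
\|\Lc_se_{a,j}\|\le e^{\pi|t|}c^{-\sigma}\theta_a^{\sigma/2+j}\Bigl(\sum_b\theta_b^\sigma\Bigr)^{1/2}\le Ce^{\pi|t|-c'(|a|+j)}
\]
for some $c'>0$. So $\Lc_s$ is a holomorphic family of trace class operators. Hadamard's inequality gives
\[
\log|\det(1-\Lc_s)|\le\sum_{a,j}\log(1+\|\Lc_se_{a,j}\|)\ll(1+|t|)^3.
\]
The factors $(\theta_b/\theta_a)^{s/2}$ cancel around a cyclic word. The usual fixed point formula \cite[Chapter 15]{Bor} therefore shows that $\tr\Lc_s^m$ is the sum of $e^{-s\ell_w}/(1-e^{-\ell_w})$ over cyclic words with $|w|=m$. Hence $\det(1-\Lc_s)=Z(s)$ for $\re s>\delta$.
\end{proof}

\section{A priori estimates for lengths and gradients}\label{sec:apriori}

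In this section $\Gamma$ has finite rank and a family through it is fixed. For a function $F$ of $\tau$, write $JF=(F(0),\nabla F(0))\in\RR^{1+d}$. The notation $F=O_1(A)$ means $|JF|\ll A$. By Lemma \ref{lem:deriv}, if two points of the form $w^\pm$ lie in different disks, then the logarithm of their distance is $O_1(1)$.

Suppose that $u,v$ are nonempty and $uv$ is a word. Multiplying matrices, and applying \eqref{eq:mobius} to $\gamma_u$ and $\gamma_v^{-1}$, we find
\begin{gather}
\lambda(uv)=\lambda(u)+\lambda(v)+2\log|v^+-u^-|,\label{eq:add}\\
(uv)^+-u^+=-\frac{c_u^{-2}}{v^+-u^-},\qquad(uv)^--v^-=-\frac{c_v^{-2}}{u^--v^+}.\label{eq:ends}
\end{gather}

\begin{lem}\label{lem:basic}
The following estimates hold.
\begin{enumerate}
\item[(a)] $\lambda(uv)=\lambda(u)+\lambda(v)+O_1(1)$. In particular $|\nabla\lambda(w)|\ll|w|$.
\item[(b)] If $w$ is cyclic, then
\[
\ell_w=\lambda(w)+2\log|w^+-w^-|+O_1(|w|e^{-\ell_w})=\lambda(w)+O_1(1).
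\]
\item[(c)] Let $x,x'$ be words, neither a prefix of the other, with longest common prefix $u$. Then $\log|x^+-x'^+|=-\lambda(u)+O_1(1)$, where $\lambda(\emptyset)=0$. The same holds for suffixes, with $x^-,x'^-$ in place of $x^+,x'^+$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{eq:add}. For (b), use \eqref{eq:mobius}, Lemma \ref{lem:deriv} and the identity $2\log|\tr\gamma_w|=\ell_w+2\log(1+e^{-\ell_w})$. For (c), write $x=uv$ and $x'=uv'$. The case $u=\emptyset$ is clear. Otherwise \eqref{eq:ends} gives
\[
x^+-x'^+=\frac{c_u^{-2}\,(v^+-v'^+)}{(v^+-u^-)(v'^+-u^-)},
\]
and $v^+,v'^+,u^-$ lie in three different disks. For suffixes, pass to the inverse words.
\end{proof}

Let $\Wc$ be the set of words that begin and end with the letter $1$. They are cyclic, and they can be concatenated freely. Any word can be turned into an element of $\Wc$ by adding at most two letters at each end. This operation is boundedly many-to-one and changes $J\lambda$ by $O(1)$.

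The next lemma isolates the interaction between two consecutive parts of a word.

\begin{lem}\label{lem:split}
Fix $p\in\Wc$. For $x,y\in\Wc$ put $\Phi(x,y)=\nabla\log|(xp)^+-y^-|$. There are functions $F_1,F_2:\Wc\to\RR^d$ such that
\[
\nabla\ell_{pyx}=F_1(y)+F_2(x)+2\Phi(x,y)+O\bigl(|pyx|\,(e^{-\lambda(p)}+e^{-\lambda(y)})\bigr),
\]
with an implied constant independent of $p,x,y$.
\end{lem}

\begin{proof}
The word $w=yxp$ is a rotation of $pyx$. By Lemma \ref{lem:basic}(b) and \eqref{eq:add},
\[
\ell_w=\lambda(y)+\lambda(xp)+2\log|(xp)^+-y^-|+2\log|w^+-w^-|+O_1(|w|e^{-\lambda(y)}).
\]
By \eqref{eq:ends} we have $w^+=y^++O_1(|y|e^{-\lambda(y)})$ and $w^-=p^-+O_1(|p|e^{-\lambda(p)})$. So $\log|w^+-w^-|$ equals $\log|y^+-p^-|$ up to the stated error, and the latter does not depend on $x$.
\end{proof}

We shall need the double difference
\[
\square(x,x';y,y')=\Phi(x,y)-\Phi(x',y)-\Phi(x,y')+\Phi(x',y').
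\]
It vanishes if $x=x'$ or $y=y'$.

\begin{lem}\label{lem:cross}
Put $\xi=(xp)^+$, $\xi'=(x'p)^+$, $z=y^-$ and $z'=y'^-$. If $\xi\ne\xi'$ and $z\ne z'$, then
\[
\square(x,x';y,y')=c\,\bigl(\nabla\log|\xi-\xi'|+\nabla\log|z-z'|+O(1)\bigr)
\]
for a real number $c$ with $|c|\asymp|\xi-\xi'|\,|z-z'|$.
\end{lem}

\begin{proof}
The left side is $\nabla\log|1+E|$, where
\[
1+E=\frac{(\xi-z)(\xi'-z')}{(\xi'-z)(\xi-z')},\qquad E=\frac{(\xi-\xi')(z-z')}{(\xi'-z)(\xi-z')}.
\]
It thus equals $c\nabla\log|E|$ with $c=E/(1+E)$. To conclude, note that $\xi,\xi'\in D_1$ and $z,z'\in D_{-1}$.
\end{proof}

\section{Mean squares over a family}\label{sec:mean}

Here is the form of Theorem \ref{thm:sep} that we use. Its proof occupies Section \ref{sec:sep}. Recall that $\nu$ was defined in \eqref{eq:nu}.

\begin{prop}\label{prop:sep}
Consider a $d$-dimensional family through a group of finite rank, and let $\eps>0$. For arbitrarily large $L$ there is a set $\Omega_*$ of at least $e^{(\delta-\eps)L}$ cyclic words, with lengths $\ell_w\in[L,L+1]$, having the following property. If $\Omega_0\subset\Omega_*$ contains at least half of $\Omega_*$, then the vectors $\nabla\ell_w$, $w\in\Omega_0$, meet at least $e^{(\delta-2\nu\delta-\eps)L}$ distinct $\rho$-cubes, where $\rho=e^{-(\nu+\eps)L}$.
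\end{prop}

Fix a smooth function $\varphi:\RR\to[0,1]$, supported in $[-1,2]$ and equal to $1$ on $[-1/2,3/2]$. We take it in a Gevrey class of order less than $2$, so that
\begin{equation}\label{eq:gevrey}
\psi(s)=\int\varphi(u)e^{su}\,du\quad\text{satisfies}\quad|\psi(s)|\ll e^{-|\im s|^{1/2}}\quad\text{for }|\re s|\le2.
\end{equation}
For a group of finite or infinite rank define
\[
S_L(t)=\sum_{w\text{ cyclic}}a_we^{-it\ell_w},\qquad a_w=\frac{\ell_w\,\varphi(\ell_w-L)}{|w|\,(1-e^{-\ell_w})}.
\]
A power of a primitive geodesic $\gamma$ is represented by several cyclic words, and their factors $\ell_w/|w|$ add up to $\ell_\gamma$. So $S_L$ depends only on the surface. We consider bounds of the form
\begin{equation}\label{eq:hyp}
|S_L(t)|\le m|t|^Pe^{\sigma L}\qquad\text{for all }L\ge m\text{ and }|t|\ge L^3.
\end{equation}

\begin{prop}\label{prop:mean}
Consider a $d$-dimensional family through a group of finite or infinite rank, and let $\delta'$ be the critical exponent of $\Gamma'$. Suppose that \eqref{eq:hyp} holds for all $\tau$ near $0$, with the same $\sigma\in\RR$ and $P,m>0$. Then
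\[
\sigma\ge\frac{\delta'}2-P\bigl(2\nu(1+\delta')+\delta-\delta'\bigr).
\]
\end{prop}

\begin{proof}
Fix a small $\eps>0$ and apply Proposition \ref{prop:sep} to $\Gamma'$. This gives $L$, $\Omega_*$ and $\rho$, with $L$ as large as we like. Implied constants below do not depend on $L$. Set
\[
r=\rho L^{-2},\qquad Q=e^{(\delta-\delta'+2\nu\delta'+3\eps)L},\qquad T_0=e^{\eps L}\rho^{-2},\qquad T=e^{\eps L}QT_0.
\]

\emph{Words with few neighbors.} Let $\Vc$ be the set of all cyclic words with $\ell_w\le L+3$. By Lemma \ref{lem:count}, $\#\Vc\le e^{(\delta+\eps)L}$. Call two words \emph{close} if their gradients lie in equal or adjacent $\rho$-cubes. Otherwise call them \emph{far}; their gradients then differ by at least $\rho$.

Say that a cube is crowded if it and the adjacent cubes contain the gradients of more than $Q$ words of $\Vc$. The number of crowded cubes is at most
\[
3^d\,\#\Vc/Q<e^{(\delta'-2\nu\delta'-\eps)L}.
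\]
So fewer than half of the words of $\Omega_*$ have their gradient in a crowded cube. Let $\Gc$ consist of the others. Then $\#\Gc\ge\frac12e^{(\delta'-\eps)L}$, and each word of $\Gc$ is close to at most $Q$ words of $\Vc$.

\emph{An inner product.} Let $\phi$ be a fixed smooth probability density supported in the unit ball of $\RR^d$. For functions of $(t,\tau)$ put
\[
\langle F,F'\rangle=\int_{|t|\ge T_0}\int F(t,ru)\overline{F'(t,ru)}\,\phi(u)\,e^{-t^2/T^2}\,du\,dt.
\]
Let $|\tau|\le r$. By Lemma \ref{lem:deriv}, only words of $\Vc$ contribute to $S_L(t,\tau)$, and $|\ell_w(\tau)-\ell_w|\ll rL$ for these words. The weights $a_w(ru)$ are nonnegative, and they and their derivatives in $u$ are $O(L)$. By \eqref{eq:lower}, $a_w(\tau)\gg1$ for $w\in\Gc$. Write
\[
e_w=a_w(\tau)e^{-it\ell_w(\tau)},\qquad S=\sum_{w\in\Vc}e_w,\qquad U=\sum_{w\in\Gc}e_w.
\]

\emph{Far pairs.} Suppose that $w,w'\in\Vc$ are far. Put $H=\ell_w-\ell_{w'}$ and $g=|\nabla H|\ge\rho$. The function $u\mapsto(H(ru)-H(0))/(rg)$ has a unit gradient at $0$. By Lemma \ref{lem:deriv}, its derivatives of each order $\ge2$ are $O(rL/\rho)=O(1/L)$ on the unit ball. For $|t|\ge T_0$ we have $|t|rg\ge e^{\eps L}L^{-2}$. Repeated integration by parts in $u$ gives $\langle e_{w'},e_w\rangle=O_A(e^{-AL})$ for every $A$. Hence the sum of $|\langle e_{w'},e_w\rangle|$ over all far pairs is at most $1$.

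\emph{Close pairs.} For any $w,w'\in\Vc$ we can put back the range $|t|<T_0$ and evaluate the Gaussian integral:
\[
\langle e_{w'},e_w\rangle=\sqrt\pi\,T\int a_wa_{w'}\,e^{-T^2(\ell_w-\ell_{w'})^2/4}\,\phi(u)\,du+O(L^2T_0),
\]
where the integrand is evaluated at $\tau=ru$. The main term is nonnegative, and it is $\gg T$ if $w=w'\in\Gc$. We use this formula for the at most $Q\,\#\Gc$ close pairs with $w\in\Gc$. Since $L^2T_0Q=o(T)$, we obtain
\[
\|U\|^2\gg T\,\#\Gc,\qquad\re\langle S-U,U\rangle\ge-o(T\,\#\Gc).
\]
So $\re\langle S,U\rangle\ge\frac12\|U\|^2$, and the Cauchy--Schwarz inequality yields
\[
\|S\|^2\ge\tfrac14\|U\|^2\gg Te^{(\delta'-\eps)L}.
\]

\emph{Conclusion.} As $T_0\ge L^3$, the bound \eqref{eq:hyp} gives $\|S\|^2\ll T^{1+2P}e^{2\sigma L}$. We have $\log T=(2\nu(1+\delta')+\delta-\delta'+7\eps)L$. Compare the two bounds, let $L\to\infty$, and then let $\eps\to0$.
\end{proof}

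\section{Separation of gradients}\label{sec:sep}

We now prove Proposition \ref{prop:sep}. The group has finite rank throughout this section.

\subsection{Blocks with a prescribed gradient}

Call $f:\RR\to\RR^d$ a \emph{full curve} if its coordinates form a basis of the polynomials of degree less than $d$.

\begin{lem}\label{lem:blocks}
For each $\eps>0$ there is a full curve $f$ with the following property. For every $\eta>0$ there are arbitrarily large $R$, an integer $q\ge e^{(\delta-\eps)R}$, and sets $\Bc(s)\subset\Wc$ for $s\in[0,1]$, such that $\Bc(s)$ consists of $q$ words with the same number of letters, and
\[
|J\lambda(b)-R\,(1,f(s))|\le\eta R\qquad\text{for all }b\in\Bc(s).
\]
\end{lem}

\begin{proof}
The series $\sum_{b\in\Wc}e^{-\sigma\lambda(b)}$ diverges for $\sigma<\delta$. So along some sequence $R_j\to\infty$ there are at least $e^{(\delta-o(1))R_j}$ words $b\in\Wc$ with $\lambda(b)\in[R_j,R_j+1]$. For these words $|b|$ and $|\nabla\lambda(b)|$ are $O(R_j)$. By pigeonholing we find a subset $\Bc_j$, still of size at least $e^{(\delta-o(1))R_j}$, on which $|b|$ is constant and $J\lambda(b)=R_j(1,v_j)+O(1)$. The vectors $v_j$ are bounded, so we may assume that $v_j\to v$.

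Choose cyclic words $g_0,\dots,g_{d-1}$ such that the vectors $u_i=\nabla\ell_{g_i}/\ell_{g_i}$ are linearly independent. Let $B_i(s)=\binom{d-1}is^i(1-s)^{d-1-i}$. These polynomials form a basis, are nonnegative on $[0,1]$, and sum to $1$. Given $s\in[0,1]$ and $M>0$, put $m_i=1+\lfloor MB_i(s)/\ell_{g_i}\rfloor$. Complete each $g_i^{m_i}$ to an element of $\Wc$ and concatenate the results. By Lemma \ref{lem:basic}(a),(b), this gives a word $g(s,M)\in\Wc$ with
\[
J\lambda(g(s,M))=M\Bigl(1,\sum_iB_i(s)u_i\Bigr)+O(1).
\]

The determinant of the vectors $v+\beta u_i$ is a polynomial in $\beta$ with nonzero leading coefficient. Fix $\beta\in(0,\eps)$ that is not a root. Then
\[
f(s)=\frac1{1+\beta}\sum_iB_i(s)\,(v+\beta u_i)
\]
is a full curve. For large $j$, the number $R=(1+\beta)R_j$ and the sets $\Bc(s)=\{b\,g(s,\beta R_j)\mid b\in\Bc_j\}$ have the required properties.
\end{proof}

\subsection{Two auxiliary lemmas}

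\begin{lem}\label{lem:chords}
Let $f$ be a full curve and $\zeta>0$. There is $\kappa>0$ such that, whenever $b\in[\zeta,1]$, $m\le d$, and $s_1,\dots,s_m\in[0,1]$ are $\zeta$-separated,
\[
\Bigl|\sum_{i=1}^mc_i\int_{s_i}^{s_i+b}f\Bigr|\ge\kappa\max_i|c_i|\qquad\text{for all }c_i\in\RR.
\]
\end{lem}

\begin{proof}
The map sending a polynomial $F$ to $s\mapsto\int_s^{s+b}F$ is an automorphism of the space of polynomials of degree less than $d$. Evaluations at $m\le d$ distinct points are linearly independent on this space. So the $m$ integrals are linearly independent vectors, and the claim follows by compactness.
\end{proof}

The second lemma is a standard regularization; compare \cite{ANSTV}.

\begin{lem}\label{lem:uniform}
Let $\Pc_1,\dots,\Pc_m$ be partitions of a nonempty finite set $\Omega_0$, and put $K=(1+\log_2\#\Omega_0)^m$. There are numbers $n_1,\dots,n_m$ and a set $\Omega'\subset\Omega_0$ with $\#\Omega'\ge\#\Omega_0/(2K)$, such that each cell of $\Pc_i$ that meets $\Omega'$ contains between $n_i/(2mK)$ and $2n_i$ elements of $\Omega'$.
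\end{lem}

\begin{proof}
By pigeonholing, there are powers of two $n_i$ and a subset $\Omega_1$ of size at least $\#\Omega_0/K$ such that every cell of $\Pc_i$ meeting $\Omega_1$ has size in $[n_i,2n_i)$. There are at most $\#\Omega_0/n_i$ such cells. Starting from $\Omega_1$, repeatedly empty any cell of any $\Pc_i$ in which fewer than $n_i/(2mK)$ elements remain. At most $\#\Omega_0/(2K)$ elements are removed in total.
\end{proof}

\subsection{The proof of Proposition \ref{prop:sep}}

Fix a rational $\eps\in(0,1/10)$, and let $f$ be given by Lemma \ref{lem:blocks}. Recall that $2k-1\le d$ and $1-2\nu=k\nu$. We choose further parameters in this order:
\begin{enumerate}
\item $\omega$, the reciprocal of an integer, with $9k\omega<\eps$, so that $5\omega<\nu$;
\item $\zeta=\eps\omega/k$, and $\kappa$ as in Lemma \ref{lem:chords};
\item $\mu$, the reciprocal of an integer, small in terms of $\kappa$, such that $\nu,\eps,\omega,\zeta$ are integer multiples of $\mu$;
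\item $\eta$, small in terms of $\mu$, and then $R\ge1/\eta$, $q$ and $\Bc(s)$ as in Lemma \ref{lem:blocks}.
\end{enumerate}
Finally $n$ is a large multiple of $1/\mu$. The constant $C$ and the implied constants depend only on the family and on $f$.

Let $\Omega$ be the set of the $q^n$ words $b_1\cdots b_n$ with $b_i\in\Bc(i/n)$. We say that the block $b_i$ has \emph{position} $i/n$. Two words \emph{agree on} a set $I\subset[0,1]$ if they have the same blocks at all positions in $I$. If $u$ is the concatenation of the blocks with positions in an interval $I$, then Lemmas \ref{lem:basic}(a) and \ref{lem:blocks} give
\begin{equation}\label{eq:profile}
J\lambda(u)=Rn\Bigl(|I|,\int_If\Bigr)+O(\eta Rn).
\end{equation}

\begin{lem}\label{lem:key}
Let $n$ be large and $\rho\le e^{-\nu Rn}$. If $\Omega_0\subset\Omega$ and $\#\Omega_0\ge q^n/n^2$, then the vectors $\nabla\ell_w$, $w\in\Omega_0$, meet more than $q^{(1-2\nu-2\eps)n}$ distinct $\rho$-cubes.
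\end{lem}

\begin{proof}
Suppose that this fails for infinitely many $n$. We refer to the multiples of $\mu$ in $[0,1]$ as mesh points.

\emph{Step 1: regularization.} For a mesh point $s$, let $\Pc_s$ be the partition of $\Omega_0$ in which two words are equivalent if their gradients lie in the same cube and they agree on $[0,s]$. For an interval $I=(s',s]$ between mesh points, let $\Qc_I$ be the partition in which two words are equivalent if they agree outside $I$. The number of these partitions does not depend on $n$. Lemma \ref{lem:uniform} gives a set $\Omega'\subset\Omega_0$ of size $q^{n-o(n)}$, on which the cells of each partition have equal sizes up to a factor $q^{o(n)}$.

The partition $\Qc_I$ has at most $q^{(1-|I|)n}$ cells, so each of its cells in $\Omega'$ has size $q^{|I|n-o(n)}$. At most $q^{(|I|-\mu)n}$ words of a cell agree with a given word on $(s-\mu,s]$. This proves:
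\begin{itemize}
\item[(A)] For each $w\in\Omega'$ there are $q^{|I|n-o(n)}$ words in $\Omega'$ that agree with $w$ outside $I=(s',s]$, but do not agree with it on $(s-\mu,s]$.
\end{itemize}

After passing to a subsequence of $n$, the cells of $\Pc_s$ in $\Omega'$ have size $q^{h(s)n+o(n)}$ for some function $h$. We have $h(1)=0$, and our assumption gives $h(0)\ge2\nu+2\eps$. A cell of $\Pc_s$ splits into at most $q^{\mu n}$ cells of $\Pc_{s+\mu}$, so $0\le h(s)-h(s+\mu)\le\mu$. Call $s$ \emph{active} if $h(s+\mu)<h(s)$. For large $n$ we then have:
\begin{itemize}
\item[(B)] If $s$ is active, each $w\in\Omega'$ has a partner in $\Omega'$ whose gradient lies in the same cube, and which agrees with $w$ on $[0,s]$ but not on $(s,s+\mu]$.
\end{itemize}
We fix one such partner for each $w$ and each active $s$.

Since $h(2\nu+\eps)\ge\eps$, there are at least $\eps/\mu$ active points in $[2\nu+\eps,1)$. So some window $[s_0,s_0+\omega)$, with $s_0\ge2\nu+\eps$ a mesh point, contains at least $\eps\omega/\mu=k\zeta/\mu$ of them. Among these we can select $k$ points that are $\zeta$-separated:
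\[
s_0+\alpha_1,\dots,s_0+\alpha_k,\qquad0\le\alpha_j\le\omega-\mu.
\]

\emph{Step 2: chains.} Write the words of $\Omega$ as $pyx$, where $p$, $y$ and $x$ consist of the blocks in $[0,s_0-\nu]$, $(s_0-\nu,s_0]$ and $(s_0,1]$ respectively. Fix a word $py_0x_0\in\Omega'$. For $j=1,\dots,k$ make the following two moves.

First use (A) to pass from $py_{j-1}x_{j-1}$ to a word $py_jx_{j-1}\in\Omega'$, where $y_j$ agrees with $y_{j-1}$ on $(s_0-\alpha_j,s_0]$ but not on $(s_0-\alpha_j-\mu,s_0-\alpha_j]$. There are at least $q^{(\nu-\omega)n}$ choices. Then pass to the partner $py_jx_j$ given by (B) for the active point $s_0+\alpha_j$.

We obtain at least $q^{k(\nu-\omega)n}$ chains, with pairwise distinct sequences $(y_1,\dots,y_k)$. For each chain, record:
\begin{itemize}
\item the whole of $x_k$;
\item the blocks of all the $x_j$ and $y_j$ with positions in $(s_0-3\omega,s_0+3\omega]$;
\item the blocks of all the $y_j$ with positions in $(s_0-\nu,s_0-\nu+2\omega]$.
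\end{itemize}
Since $1-s_0\le k\nu-\eps$, there are at most $q^{(k\nu-\eps+8k\omega)n}$ possible records. As $9k\omega<\eps$, two distinct chains $(x_j,y_j)_j$ and $(x_j',y_j')_j$ have the same record. In particular $x_0'=x_0$ and $x_k'=x_k$.

\emph{Step 3: a linear relation.} By \eqref{eq:profile}, both $\lambda(p)$ and $\lambda(y_j)$ are at least $(\nu-C\eta)Rn$. The gradients of $py_jx_{j-1}$ and $py_jx_j$ lie in the same cube. So Lemma \ref{lem:split} gives
\[
\Phi(x_{j-1},y_j)-\Phi(x_j,y_j)=\tfrac12\bigl(F_2(x_j)-F_2(x_{j-1})\bigr)+O(e^{-(\nu-C\eta)Rn}).
\]
Sum this over $j$. The right side telescopes, and up to the error it takes the same value for both chains. Subtract the two sums, first replacing each $y_j$ by $y_j'$ and then each $x_j$ by $x_j'$. The result is
\begin{equation}\label{eq:relation}
\sum_{j=1}^k\square(x_{j-1},x_j;y_j,y_j')+\sum_{j=1}^{k-1}\square(x_j,x_j';y_{j+1}',y_j')=O(e^{-(\nu-C\eta)Rn}).
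\end{equation}
There are $2k-1\le d$ terms. We discard those in which one of the two pairs consists of equal words.

Consider a remaining term $\square(x,x';y,y')$. Suppose that $x,x'$ have exactly $\alpha n$ initial blocks in common, and that $y,y'$ have exactly $\beta n$ final blocks in common. Attach to the term the interval $I=(s_0-\beta,s_0+\alpha]$. Blocks at the same position have the same number of letters. So the longest common prefix of $xp$ and $x'p$ consists of these $\alpha n$ blocks and part of one more, and similarly for the longest common suffix of $y$ and $y'$. Lemmas \ref{lem:basic}(c) and \ref{lem:cross}, together with \eqref{eq:profile}, show that the term equals
\begin{equation}\label{eq:term}
-c\,Rn\Bigl(\int_If+O(\eta)\Bigr),\qquad\text{where}\quad\log|c|=-\bigl(|I|+O(\eta)\bigr)Rn.
\end{equation}
By the construction of the chains and the equality of the records,
\begin{align*}
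&\alpha\in[\alpha_j,\alpha_j+\mu),\quad\beta\ge3\omega&&\text{for the $j$-th term of the first sum},\\
&\beta\in[\alpha_{j+1},\alpha_{j+1}+\mu),\quad\alpha\ge3\omega&&\text{for the $j$-th term of the second sum}.
\end{align*}

\emph{Step 4: the relation is impossible.} The chains are distinct, so $y_j\ne y_j'$ for some $j$. These two words agree on $(s_0-\nu,s_0-\nu+2\omega]$. Hence the $j$-th term of the first sum has $\beta<\nu-2\omega$ and $|I|<\nu-\omega$. Let $b$ be the least value of $|I|$ among the remaining terms. Then
\[
3\omega\le b<\nu-\omega.
\]
Call a term \emph{leading} if $|I|\le b+\mu$. The endpoints of the interval of a leading term are within $2\mu$ of those of $[s,s+b]$, where
\[
s=s_0+\alpha_j-b\quad\text{in the first sum},\qquad s=s_0-\alpha_{j+1}\quad\text{in the second sum}.
\]
Points of the first kind lie in $[0,s_0-2\omega]$, and points of the second kind lie in $(s_0-\omega,s_0]$. The $\alpha_j$ are $\zeta$-separated and $\zeta\le\omega$. So the points $s$ attached to the leading terms are $\zeta$-separated.

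By Lemma \ref{lem:chords} and \eqref{eq:term}, the sum of the leading terms has norm at least
\[
\bigl(\kappa-C(\mu+\eta)\bigr)Rn\max_{\text{leading}}|c|\ \ge\ \tfrac12\kappa\,Rn\,e^{-(b+C\eta)Rn}.
\]
The other terms are $O(Rn\,e^{-(b+\mu-C\eta)Rn})$. So is the right side of \eqref{eq:relation}, because $b+\mu\le\nu$. Since $\eta$ is small in terms of $\mu$, this is a contradiction for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sep}]
By \eqref{eq:profile} and Lemma \ref{lem:basic}(b), every $w\in\Omega$ has $\ell_w=(1+O(\eta))Rn$. So some interval $[L,L+1]$, with $L=(1+O(\eta))Rn$, contains the lengths of at least $q^n/(CRn)$ words of $\Omega$. Let $\Omega_*$ be the set of these words. For large $n$ we have $\#\Omega_*\ge2q^n/n^2$ and $\#\Omega_*\ge e^{(\delta-2\eps)L}$.

The number $\rho=e^{-(\nu+4\eps)L}$ is at most $e^{-\nu Rn}$. By Lemma \ref{lem:key}, the gradients of any half of $\Omega_*$ meet at least
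\[
q^{(1-2\nu-2\eps)n}\ge e^{(\delta-2\nu\delta-4\eps)L}
\]
distinct $\rho$-cubes. The same argument applies to any smaller $\rho$. This proves the proposition with any number $\ge4\eps$ in place of $\eps$, and $\eps$ was arbitrarily small.
\end{proof}

Theorem \ref{thm:sep} is the case $\Omega_0=\Omega_*$.

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The explicit formula}

The following is a version of the approximate trace formula of \cite{JN}.

\begin{lem}\label{lem:explicit}
Let $-2<\sigma_0<\sigma<1$. In finite rank let $P\ge\delta$. In infinite rank let $P=3$ and assume $\sigma_0>0$. If $Z$ has finitely many zeros with $\re s>\sigma_0$, then \eqref{eq:hyp} holds for some integer $m$.
\end{lem}

\begin{proof}
By \eqref{eq:zeta} and Fourier inversion,
\[
S_L(t)=\frac1{2\pi i}\int_{\re s=2}\frac{Z'(s)}{Z(s)}\,\psi(s-it)\,e^{(s-it)L}\,ds.
\]
The function $\log Z$ is bounded on $\{\re s\ge2\}$. For large $|y|$ it is holomorphic in the open disk with center $2+iy$ and radius $2-\sigma_0$. Proposition \ref{prop:growth} and the Borel--Carath\'eodory inequality then give a number $Y$ such that
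\[
|Z'(s)/Z(s)|\ll|\im s|^P\qquad\text{for }\sigma\le\re s\le2,\quad|\im s|\ge Y.
\]
Move the parts of the contour with $|\im s|\ge Y$ to the line $\re s=\sigma$. By \eqref{eq:gevrey} they contribute $O(|t|^Pe^{\sigma L})$. What remains is a fixed compact path, which contributes $O(e^{2L-(|t|-Y)^{1/2}})$. For $|t|\ge L^3$ and $L$ large, this is at most $e^{\sigma L}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:infinite}}

Let $\Ec(\sigma,P,m)$ be the set of points of $\Tc$, or of $\Sc$, at which \eqref{eq:hyp} holds. By \eqref{eq:lower}, near any point $S_L(t)$ is a finite sum of continuous functions. So $\Ec(\sigma,P,m)$ is closed, and its boundary is nowhere dense. We show that every exceptional point lies on one of these boundaries, with $\sigma,P$ rational and $m$ an integer.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $X\in\Tc$ satisfies $G(X)<\delta/2-2\nu\delta(1+\delta)$. The right side exceeds $-1$. So we can choose rationals $P>\delta$ and $\sigma$ with
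\[
\max(G(X),-2)<\sigma<\frac\delta2-2\nu P(1+\delta).
\]
By Lemma \ref{lem:explicit}, $X\in\Ec(\sigma,P,m)$ for some $m$. By Proposition \ref{prop:mean}, with $\delta'=\delta$, it is not an interior point of this set. Hence $G(X)\ge\delta/2-2\nu\delta(1+\delta)$ for generic $X\in\Tc$. The first assertion follows since $\nu\le2/(d+4)$. For the second, take $d=3|\chi|$ and use $\delta<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
The continuation of $Z$ is part of Proposition \ref{prop:growth}. Suppose that for some $\Gamma\in\Sc$ and some $\sigma_0\in(0,\delta/2)$, the function $Z$ has finitely many zeros with $\re s>\sigma_0$. Choose a rational $\sigma\in(\sigma_0,\delta/2)$. By Lemma \ref{lem:explicit}, $\Gamma\in\Ec(\sigma,3,m)$ for some $m$.

Assume that $\Gamma$ is an interior point. For each $N\ge2$, deform the first $N$ generators along a chart of the Teichm\"uller space of $\Gamma_N\backslash\Hyp$, and keep the others fixed. This is a family of dimension $d=3N-3$, and \eqref{eq:hyp} holds along it near $\tau=0$. Writing $\delta_N$ for the exponent of $\Gamma_N$, Proposition \ref{prop:mean} gives
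\[
\sigma\ge\frac{\delta_N}2-3\Bigl(\frac8{3N+1}+\delta-\delta_N\Bigr).
\]
The right side tends to $\delta/2$ as $N\to\infty$, a contradiction. So $\Gamma$ lies on the boundary of $\Ec(\sigma,3,m)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:twist}]
The $d$ twist parameters are part of a system of Fenchel--Nielsen coordinates, so they sweep out a submanifold of dimension $d$. Apply Theorem \ref{thm:main} and note that $4\delta(1+\delta)/(d+4)<8/d\le\eps$.
\end{proof}

\end{document}
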